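\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dive}{\mathop{\mathrm{div}}}
\newcommand{\curl}{\mathop{\mathrm{curl}}}
\newcommand{\sgn}{\mathop{\mathrm{sgn}}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\step}[2]{\par\medskip\noindent\underline{\em Step #1}\hspace{0.3cm}#2\par\smallskip\noindent}

\begin{document}

\title{Fast steady magnetic reconnection in resistive Magnetohydrodynamics}
\author{Claude}
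\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth steady solutions of the two-dimensional incompressible Magnetohydrodynamics equations in a disc, with uniform viscosity and resistivity and with no body force, whose magnetic lines reconnect at a fast rate. When the viscosity is fixed and the resistivity $\eta$ tends to zero, the energy and the dissipation stay bounded, while the reconnection rate is at least a negative power of $|\log\eta|$. Hence no power law, and in particular not that of Sweet and Parker, limits steady reconnection at bounded energy.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the two-dimensional system
\begin{equation}\label{eq:mhd}\tag{MHD}
\begin{cases}
\partial_t u+(u\cdot \nabla)u+\nabla P=\nu\Delta u+(b\cdot \nabla)b,\\
\partial_t b+(u\cdot \nabla)b=(b\cdot \nabla)u+\eta\Delta b,\\
\dive u=\dive b=0,
\end{cases}
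\end{equation}
for the velocity $u$, the magnetic field $b$ and the total pressure $P$ of a conducting fluid. The viscosity $\nu$ and the resistivity $\eta$ are positive constants. Write $u=\nabla^\perp\phi$ and $b=\nabla^\perp\psi$, with $\nabla^\perp=(\partial_y,-\partial_x)$. For a steady solution the second equation integrates to Ohm's law
\begin{equation}\label{ohm}
u\cdot\nabla\psi-\eta\Delta\psi=E,
\end{equation}
where the electric field $E$ is a constant. At a null point of $b$ we have $E=\eta\curl b$. This number is the magnetic flux that crosses the null per unit time, and it is called the \emph{reconnection rate}.

Solar flares release their energy in a time which seems almost insensitive to the very small resistivity of the corona. The central problem of reconnection theory is therefore whether reconnection can be \emph{fast}, meaning that $E$ decays at most logarithmically as $\eta\to0$; see \cite{PF}. The model of Sweet \cite{Sw} and Parker \cite{Pa} gives $E\sim\eta^{1/2}$, which becomes $E\sim\eta^{3/4}$ when the viscosity is fixed \cite{PMW}. Petschek \cite{Pe} proposed in 1964 a steady configuration with $E\sim|\log\eta|^{-1}$, but he did not solve the equations near the null. Simulations with uniform resistivity return to the Sweet--Parker layer \cite{Bi,UK}, and it is widely believed that fast steady reconnection requires a modification of Ohm's law. Fast unsteady regimes are seen numerically \cite{HB}; see \cite{LU} for a review.

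Exact steady solutions were found by Sonnerup and Priest \cite{SP} and by Craig and Henton \cite{CrH}, see also \cite{FC}. In these solutions $E$ can be prescribed, but the field piles up along a line. For example, if $u=(x,-y)$ and $b=(b_1(y),0)$, the magnetic energy in the unit disc is at least of order $E^2\eta^{-1/2}$. Bounded energy then allows only $E=O(\eta^{1/4})$.

The rigorous study of changes of magnetic topology began with Caro, Ciampa and Luc\`a \cite{CCL}, who built on the work \cite{ELP} on vortex lines. In their examples the reconnection is due to the diffusion of a field which oscillates at a scale of order $\eta^{1/2}$, and they mention a better understanding of the Sweet--Parker model as a motivation. Ciampa and Luc\`a \cite{CL} later used enhanced dissipation to obtain three-dimensional solutions whose topology changes before the resistive time. Reconnection caused by electron inertia, which is absent from \eqref{eq:mhd}, is studied in \cite{CoH,BCGH}. As far as we know, no family of steady solutions of \eqref{eq:mhd} with bounded energy had been shown to reconnect fast. We prove that such families exist.

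\begin{thm}\label{thm:main}
There is an absolute constant $K$ with the following property. Let $\nu,\eta>0$ satisfy $\nu/\eta\geq K$, and set $\ell=\log(\nu/\eta)$. Then \eqref{eq:mhd} has a smooth steady solution in the unit disc such that $u(0)=b(0)=0$,
\begin{equation}\label{bounds}
\|u\|_{L^\infty}+\|b\|_{L^2}\leq\nu,\qquad \nu\|\nabla u\|_{L^2}^2+\eta\|\nabla b\|_{L^2}^2\leq\nu^3,
\end{equation}
and
\begin{equation}\label{rate}
E=\eta\curl b(0)\geq\nu^2\,\ell^{-K}.
\end{equation}
\end{thm}

Integrating \eqref{ohm} over the disc, one sees that \eqref{bounds} forces $|E|\leq2\nu^2$. So \eqref{rate} is the largest possible rate, up to the logarithm. The case to keep in mind is $\nu=1$ and $\eta\to0$, but the rate is still logarithmic if $\nu$ tends to zero like a power of $1/|\log\eta|$.

The next theorem shows that the magnetic lines are really cut and rejoined, in a logarithmic time and over distances which are only logarithmically small. In our solutions $\phi$ is odd and $\psi$ is even in each variable. Thus, if $(x(t),y(t))$ is the trajectory of a fluid particle, so are the four curves $(\pm x(t),\pm y(t))$.

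\begin{thm}\label{thm:main2}
The solution in Theorem \ref{thm:main} can be chosen so that $u$ has a trajectory $(x(t),y(t))$, $0\leq t\leq T$, contained in the closed disc of radius $1/2$, with
$$
T\leq\nu^{-1}\ell^{K},\qquad x(t),\,y(t)\geq\ell^{-K},
$$
and with the following properties. At $t=0$ the magnetic line through $(x,y)$ contains $(-x,y)$ and does not meet the $x$-axis. At $t=T$ the magnetic line through $(x,y)$ contains $(x,-y)$ and does not meet the $y$-axis.
\end{thm}

\begin{rem}
As in the classical steady models, the solutions are driven from the boundary of the disc, where the fluid enters and leaves. Their boundary values are part of the construction and depend on $\eta$. The bound on $b$ is in energy: pointwise we only have $|b|=O(\eta^{-1/4})$ for fixed $\nu$. We do not address stability, the case $\nu\sim\eta$, or the removal of the logarithm.
\end{rem}

Our mechanism is not that of Petschek, and we first describe it heuristically. If the flow has strain rate $S$ at the null, the field piles up to the size $E(\eta S)^{-1/2}$. For $\nu=1$ and $E\sim1$, its stress is smaller than the viscous stress when $S\gg\eta^{-1/2}$. So we want a flow whose speed is still of order one at distance $\eta^{1/2}$ from its stagnation point. A bounded Stokes flow cannot do this, by interior regularity.

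We obtain such a flow by placing strands of magnetic field along its separatrices. A field $g'(\phi)u$, parallel to the velocity, solves the ideal induction equation, and its Lorentz force is $g'(\phi)^2(u\cdot\nabla)u$. We take $g'(\phi)^2\approx c/|\phi|$ with $c$ small. This choice has two properties.
\begin{enumerate}[$i)$]
\item At each dyadic scale the strands are a small perturbation inside the quadrants. The flow is then close to an explicit corner flow, which has no other stagnation point.
\item The tensions of the strands of all the smaller scales add up along the axes. After $j$ scales the total is of order $cj$, and the axes act like taut conveyor belts. The speed changes only by a factor $1+O(1/(cj))$ from one scale to the next.
\end{enumerate}
The speed is therefore constant up to a power of the logarithm. We then add the field which reconnects, and we correct for the resistivity by a fixed point argument. The main difficulty is that the stress of this field is too large in $L^2$ for a direct perturbation. We use instead that the field is almost parallel to $u$.

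The idea of replacing a thin stressed layer in a Stokes flow by a line under tension comes from the theory of birefringent strands in polymer flows \cite{HRC}. The limiting corner flows are those of Taylor's scraping problem, see \cite{Mo}.

\subsection{Organization of the paper}
Section \ref{Sec:corner} describes the corner flows. In Section \ref{Sec:block} we use them to construct the flow with strands on the whole plane. Sections \ref{Sec:ind} and \ref{Sec:force} contain the estimates for the induction equation and for the Lorentz force. Theorems \ref{thm:main} and \ref{thm:main2} are proved in Section \ref{Sec:proof}.

\subsection{Notations and preliminaries}
A point $z=(x,y)$ has polar coordinates $(r,\theta)$, and $d=\min(|x|,|y|)$ is its distance from the axes. The open first quadrant is $Q$. The disc of centre $z$ and radius $\rho$ is $\B_\rho(z)$, and $\B_\rho=\B_\rho(0)$. We set $(w_1,w_2)^\perp=(w_2,-w_1)$. A function on the plane is called \emph{odd} (\emph{even}) if it is odd (even) in each variable separately. A vector field is \emph{symmetric} if it equals $\nabla^\perp\Phi$ with $\Phi$ odd. In that case $\Phi$ and $\nabla\Phi$ have zero mean on every annulus centred at the origin, so Poincar\'e's inequality applies to them there.

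The letter $K$ denotes absolute constants. Up to the end of Section \ref{Sec:block}, $X\lesssim Y$ means $X\leq KY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$.

We will use the following standard facts. If $-\Delta v+\nabla p=F$ and $\dive v=0$ in $\B_2(z)$, then (see \cite[Chapter IV]{Ga})
\begin{equation}\label{stokes}
\|\nabla^2v\|_{L^s(\B_1(z))}\lesssim\|F\|_{L^s(\B_2(z))}+\|\nabla v\|_{L^2(\B_2(z))},\qquad s=2,4 .
\end{equation}
If a measure satisfies $\mu(\B_s(z))\leq s^{1/2}$ for all discs, and $w$ is supported in $\B_3$, the trace inequality of Adams \cite{Ad} gives
\begin{equation}\label{adams}
\|w\|_{L^2(\mu)}\lesssim\|\nabla w\|_{L^{8/5}}\lesssim\|\nabla w\|_{L^2}.
\end{equation}
Finally, let $w$ be supported in $\B_{4R}$, $R\geq2$, and let $Iw=|z|^{-1}*|w|$. Splitting the kernel at $|z|=R^{-4}$, in the spirit of \cite{BG}, we get
\begin{equation}\label{log}
\begin{split}
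\|Iw\|_{L^\infty(\B_{4R})}&\lesssim(\log R)^{1/2}\|w\|_{L^2}+R^{-2}\|w\|_{L^4},\\
\|Iw\|_{L^2(\B_{4R})}&\lesssim(\log R)^{1/2}\|w\|_{L^1}+R^{-2}\|w\|_{L^2}.
\end{split}
\end{equation}

\section{Corner flows}\label{Sec:corner}

Given a locally bounded function $G$, we consider the linear system
\begin{equation}\label{lin}
-\Delta U+\nabla P=(\nabla^\perp G\cdot\nabla)U,\qquad\dive U=0 .
\end{equation}
Its weak form is $\fa_G(U,V)=0$ for all divergence-free test fields $V$, where
$$
\fa_G(U,V)=\int\nabla U:\nabla V+G\,\{U,V\},\qquad\{U,V\}=\partial_xU\cdot\partial_yV-\partial_yU\cdot\partial_xV .
$$
Note that $\fa_G(V,V)=\|\nabla V\|_{L^2}^2$ whatever the size of $G$, and that \eqref{lin} is invariant under dilations. We fix a smooth probability density $\vartheta$ supported in $(-1,1)$. A symmetric field is measured at the scale $e^t$ by
$$
N(t)=\|\nabla U\|_{L^2(e^t/2<r<2e^t)}
$$
and by its mean outflow and inflow speeds
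$$
A(t)=\int\vartheta(s)\,U_1(e^{t+s},0)\de s,\qquad B(t)=-\int\vartheta(s)\,U_2(0,e^{t+s})\de s .
$$

The model case is $G=C\sgn(xy)$ in $\R^2\setminus\{0\}$, where the constant $C\geq0$ is the \emph{tension}. For symmetric $U$ and $V$, with $V$ supported away from the origin,
\begin{equation}\label{bracket}
\int_Q\{U,V\}=-\int_0^\infty (V_1\partial_xU_1)(x,0)\de x+\int_0^\infty (V_2\partial_yU_2)(0,y)\de y .
\end{equation}
So for $U=\nabla^\perp\Phi$ the model problem reads
\begin{equation}\label{corner}
\begin{cases}
\Delta^2\Phi=0&\mbox{in }Q,\\
\Phi=\Phi_{yy}+C\Phi_{xy}=0&\mbox{for }y=0,\\
\Phi=\Phi_{xx}-C\Phi_{xy}=0&\mbox{for }x=0 .
\end{cases}
\end{equation}
We also allow $C=\infty$, in which case the boundary conditions are $\Phi=\Phi_{xy}=0$.

We look for solutions $\Phi=r^{1+\alpha}f(\theta)$. For $\alpha\neq\pm1$, the biharmonic equation and the condition $\Phi=0$ give $f=a_1f_1+a_2f_2$, where
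$$
f_1=\sin\theta\,\frac{\sin\alpha(\frac\pi2-\theta)}{\alpha},\qquad f_2=\cos\theta\,\frac{\sin\alpha\theta}{\alpha},
$$
with the obvious meaning at $\alpha=0$. Let $s_\alpha=\alpha^{-1}\sin\frac{\pi\alpha}2$. Then
\begin{equation}\label{slopes}
\begin{gathered}
A_f:=f'(0)=s_\alpha a_1+a_2,\qquad B_f:=-f'(\tfrac\pi2)=a_1+s_\alpha a_2,\\
f''(0)=-2a_1\cos\tfrac{\pi\alpha}2,\qquad f''(\tfrac\pi2)=-2a_2\cos\tfrac{\pi\alpha}2 .
\end{gathered}
\end{equation}
For such a field $B(t)/A(t)=B_f/A_f$. The remaining boundary conditions are $f''+C\alpha f'=0$ at both ends, that is
\begin{equation}\label{bc}
2a_1\cos\tfrac{\pi\alpha}2=C\alpha A_f,\qquad 2a_2\cos\tfrac{\pi\alpha}2=-C\alpha B_f .
\end{equation}

\begin{lem}\label{lem:liouville}
Let $U=\nabla^\perp\Phi\in H^1_{\rm loc}(\R^2\setminus\{0\})$ be a symmetric weak solution of \eqref{corner} with $N(t)=O(e^{3|t|/2})$.
\begin{enumerate}[(i)]
\item If $C<\infty$, then $\Phi$ is a combination of two homogeneous solutions of degrees $1+\alpha$ and $1-\alpha$, where $\alpha=\alpha(C)\in(0,1]$. The first one, called the growing mode, satisfies $1/3<B_f/A_f\leq1$.
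\item If $C=\infty$, then $\Phi=r(a_1f_1+a_2f_2)$ with $\alpha=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The problem is elliptic: on $ye^{i\xi x-|\xi|y}$ the second boundary operator gives the factor $-2|\xi|+iC\xi$, or $i\xi$ if $C=\infty$, which is not zero. After a mollification in $\log r$ we may assume that $\Phi$ is smooth up to the sides of $Q$, with the corresponding bounds on all its derivatives. By Kondrat'ev's theorem (\cite{Ko}, \cite[Chapter 6]{KMR}), $\Phi$ is a finite sum of terms $r^{1+\alpha}(\log r)^jf(\theta)$, where $\alpha$ is a zero of the characteristic determinant with $|\mathrm{Re}\,\alpha|<2$. The solutions of this form span a space whose dimension is the number of those zeros, counted with multiplicity.

The determinant of \eqref{bc} is $(4+C^2)\cos^2\frac{\pi\alpha}2-C^2(1-\alpha^2)$. We complete $f_1,f_2$ to a system of four solutions of the ordinary differential equation for $f$ by adding $\cos\theta\cos\alpha\theta$ and $\sin\theta\cos\alpha(\frac\pi2-\theta)$, whose end values are $(1,0)$ and $(0,1)$. The Wronskian of this system is a constant multiple of $1-\alpha^2$. Hence the characteristic determinant is a multiple of the entire function
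$$
D(\alpha)=\frac{\cos^2\frac{\pi\alpha}2}{1-\alpha^2}-\mu,\qquad\mu=\frac{C^2}{4+C^2}\in[0,1].
$$
On the lines $\mathrm{Re}\,\alpha=\pm2$ the numerator is positive and the denominator is never a positive number, so $D\neq0$ there. Also $D\neq0$ between these lines when $|\mathrm{Im}\,\alpha|$ is large. The number of zeros in the strip is therefore independent of $\mu$. For $\mu=0$ they are the simple zeros $\pm1$. For $0<\mu<1$ there is a zero $\alpha\in(0,1)$, so they are $\pm\alpha$. For $\mu=1$ there is a double zero at $0$, which gives (ii).

For $C=0$ the growing mode is $xy$. For $0<C<\infty$, \eqref{bc} shows that $A_f\neq0$, $a_1/A_f>0$ and $a_2=-wa_1$, where $w=B_f/A_f$. Then \eqref{slopes} gives $w+1/w=2s_\alpha$ and $w<s_\alpha$, so $w$ is the smaller root. Since $2\leq2s_\alpha\leq\pi<10/3$, we get $1/3<w\leq1$.
\end{proof}

Let $\cM$ be the set of the growing modes, for all $C<\infty$, together with the fields in (ii) for which $1/4\leq B_f/A_f\leq2$. All are normalized by $A(0)=1$.

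\begin{lem}\label{lem:family}
The set $\cM$ is compact for the uniform convergence on $\{1/3\leq r\leq3\}$. There is an even function $\sigma_0$, homogeneous of degree one and smooth away from the origin, such that on this annulus every $U=\nabla^\perp\Phi\in\cM$ satisfies
$$
\frac{\Phi}{xy}\approx1,\qquad U\cdot\nabla\sigma_0\approx1 .
$$
Moreover $|\sigma_0|\leq r$, with $\sigma_0=r$ in a sector around the $x$-axis and $\sigma_0=-r$ in a sector around the $y$-axis.
\end{lem}

\begin{proof}
The growing mode depends continuously on $C$, because $\alpha(C)$ is a simple zero. As $C\to\infty$ we have $\alpha(C)\to0$, and by \eqref{slopes} its limit points belong to $\cM$. So the profiles $f$ form a compact subset of $C^2[0,\frac\pi2]$.

For $0\leq\alpha<1$ the function $\alpha\sin\theta/\sin\alpha\theta$ decreases on $(0,\frac\pi2)$, and hence so does $f_1/f_2$. Thus $f/f_2$ is monotone. Its end values $A_f$ and $B_f/s_\alpha$ are positive, so $f>0$. This also holds for $\alpha=1$, and by compactness $f\approx\sin2\theta$. There is also $\theta_0>0$ such that $f'\gtrsim1$ on $[0,\theta_0]$ and $-f'\gtrsim1$ on $[\frac\pi2-\theta_0,\frac\pi2]$.

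We take $\sigma_0=r\varsigma(\theta)$ in $Q$. Here $\varsigma$ is nonincreasing, equals $1$ near $0$ and $-1$ near $\frac\pi2$, and is a positive multiple of $\sinh K(\frac\pi4-\theta)$ on $[\theta_0,\frac\pi2-\theta_0]$. On that interval $-\varsigma'>K|\varsigma|$. Since
$$
U\cdot\nabla\sigma_0=r^\alpha\big(f'\varsigma-(1+\alpha)f\varsigma'\big),
$$
the claim follows for $K$ large.
\end{proof}

\section{The building block}\label{Sec:block}

Fix a smooth function $0\leq\varrho\leq1$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Given $c>0$, we define an even function $g$ and an odd function $\Gamma$ on $\R$ by
$$
g(0)=\Gamma(0)=0,\qquad g'(s)=\varrho(s)\sqrt{c/s}\quad(s>0),\qquad\Gamma'=(g')^2 .
$$
Thus $0\leq s\Gamma'(s)\leq c$ for $s>0$, and $\Gamma(s)=c\log s+O(c)$ for $s\geq1$. The aim of this section is the following result.

\begin{prop}\label{prop:block}
For every sufficiently small $c>0$ there is a smooth symmetric field $U=\nabla^\perp\Phi$ on $\R^2$, with $\Phi_{xy}(0)>0$, which solves
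\begin{equation}\label{block}
-\Delta U+\nabla P=\Gamma'(\Phi)\,(U\cdot\nabla)U .
\end{equation}
There is $k=k(c)$ such that, with $\ell_r=2+\log_+r$,
\begin{gather}
|U|+|\nabla U|+\|\nabla U\|_{H^1(\B_r)}\leq\ell_r^{k},\label{upper}\\
\frac{\Phi}{xy}\geq\frac{\ell_r^{-k}}{1+r},\qquad U\cdot\nabla\sigma_0\geq\ell_r^{-k}\frac{r}{1+r}.\label{lower}
\end{gather}
Moreover, for all odd and compactly supported $h\in H^2(\R^2)$,
\begin{equation}\label{hardy}
\Big\|\frac h\Phi\,\nabla U\Big\|_{L^2}\leq K\|\nabla^2h\|_{L^2},
\end{equation}
with $K$ independent of $c$.
\end{prop}

Equation \eqref{block} is \eqref{lin} with $G=\Gamma(\Phi)$, so we start with the linear problem. We say that $G$ is \emph{$\lambda$-admissible} if it is bounded and odd, its support is compact and disjoint from the axes, and
\begin{equation}\label{adm}
0\leq G(z)\leq G(z')+\lambda\Big(1+\Big|\log\frac r{r'}\Big|+\log_+\frac{xy}{x'y'}\Big),\qquad z,z'\in Q .
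\end{equation}
This class is invariant under dilations. The tension at the scale $e^t$ is $C(t)=G(e^t,e^t)$. By \eqref{adm},
\begin{equation}\label{nearconst}
|G-C(0)\sgn(xy)|\lesssim\lambda\big(1+|\log|x||+|\log|y||\big).
\end{equation}
The tension can be arbitrarily large, and all the estimates below are uniform with respect to it.

\subsection{Regularity and compactness}

\begin{lem}\label{lem:morrey}
Let $G$ be $\lambda$-admissible with $\lambda$ small, and let $U\in H^1_{\rm loc}$ be a symmetric solution of \eqref{lin}. Then
$$
\int_{\B_s(z)}|\nabla U|^2\lesssim(se^{-t})^{1/2}N(t)^2\qquad\mbox{for }|z|=e^t,\ s\leq e^t/10 .
$$
\end{lem}

\begin{proof}
We use Campanato's method \cite{Gi}, freezing $G$ only in the direction of the nearest axis.

\step{1}{Layered coefficients.}
Let $G_0(y)$ be smooth and odd, with $|yG_0'|\leq1$. Let $W$ be a divergence-free solution of
$$
-\Delta W+\nabla p=G_0'\,\partial_xW\qquad\mbox{in }\cS_1,\qquad\cS_s:=(-s,s)^2,
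$$
with $W_1$ even in $y$, $W_2$ odd in $y$ and $\|\nabla W\|_{L^2}=1$. In the upper half of $\cS_1$ the right-hand side is bounded in $H^{-1}$, by Hardy's inequality. So $p$, normalized to have zero mean, is bounded in $L^2$ there. Since $p$ is even in $y$, it is bounded in $L^2(\cS_1)$. The equation now gives
$$
\|p\|_{L^2(\cS_1)}+\|G_0'\partial_xW\|_{H^{-1}(\cS_1)}\lesssim1 .
$$
The field $w=\partial_xW$ solves the same system, with pressure $\partial_xp$. Testing with $\zeta^4w$, where $\zeta$ is a cut-off function, we find
$$
\int\zeta^4|\nabla w|^2=-\int(\nabla\zeta^4\cdot\nabla)w\cdot w-\int p\,\partial_x(w\cdot\nabla\zeta^4)-\frac12\int G_0'\partial_xW\cdot w\,\partial_x\zeta^4 .
$$
Each term on the right is $\lesssim1+\|\zeta^2\nabla w\|_{L^2}$. Therefore
\begin{equation}\label{tang}
\|\nabla\partial_xW\|_{L^2(\cS_{1/2})}\lesssim1 .
\end{equation}
It follows that $\int_{|y|<1/2}|\nabla W|^2\de y\lesssim1$ for every $|x|<1/2$. Hence $\int_{\cS_\tau}|\nabla W|^2\lesssim\tau$.

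\step{2}{Iteration.}
By scaling we take $t=0$. Set $G_0(y)=\int\vartheta(s)G(1,ye^s)\de s$. By \eqref{adm} we have $|yG_0'|\lesssim\lambda$, and $|G-G_0|\lesssim\lambda$ near $(1,0)$. In a small square centred on the $x$-axis near this point, let $W$ solve \eqref{lin} with coefficient $G_0$ and with the boundary values of $U$. The coercivity of $\fa_{G_0}$ gives, on this square,
\begin{equation}\label{freeze}
\|\nabla(U-W)\|_{L^2}\lesssim\lambda\|\nabla U\|_{L^2}.
\end{equation}
By Step 1, shrinking the square by a factor $\tau$ multiplies the Dirichlet integral of $U$ by at most $K(\tau+\lambda^2)$. The same holds on the other half-axes. It also holds for squares whose distance from the axes exceeds their side: there $G$ is within $O(\lambda)$ of a constant, and a constant does not contribute to \eqref{lin}.

We fix $\tau$, and then $\lambda$, so that $K(\tau+\lambda^2)\leq\tau^{1/2}$. We iterate with squares centred on the nearest axis down to the size $d(z)$, and then with squares centred at $z$. This proves the lemma.
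\end{proof}

We also need equations for $A$ and $B$. Let $V^A,V^B$ be symmetric test fields supported in $\{1/3<r<3\}$. We choose $V^A$ vanishing on the $y$-axis, with $V_1^A(x,0)=\vartheta(\log x)$ for $x>0$, and $V^B$ vanishing on the $x$-axis, with $V^B_2(0,y)=\vartheta(\log y)$ for $y>0$. The weak formulation, \eqref{bracket} and \eqref{nearconst} give
\begin{equation}\label{belt}
C(0)\begin{pmatrix}A'(0)\\B'(0)\end{pmatrix}=\int_Q\begin{pmatrix}\nabla U:\nabla V^A\\ \nabla U:\nabla V^B\end{pmatrix}+O\big(\lambda\|\nabla U\|_{L^2(1/3<r<3)}\big).
\end{equation}
For the fields in Lemma \ref{lem:liouville}(ii), an integration by parts and \eqref{slopes} show that the integral on the right equals $(2a_1,-2a_2)$.

\begin{lem}\label{lem:compact}
Let $U_j$ be symmetric solutions of \eqref{lin} with $\lambda_j$-admissible coefficients. Assume that $\lambda_j\to0$, that $C_j(0)\to C\in[0,\infty]$, and that the functions $N_j$ are locally uniformly bounded. Then a subsequence converges to a solution of \eqref{corner}, locally uniformly and strongly in $H^1_{\rm loc}$ away from the origin.
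\end{lem}

\begin{proof}
By Lemma \ref{lem:morrey} the sequence is locally bounded in $C^{1/4}$. So a subsequence converges locally uniformly and weakly in $H^1_{\rm loc}$ to a field $U$. By \eqref{nearconst} the limit solves \eqref{corner}. When $C=\infty$, we use first test fields supported in $Q$, and then general ones after dividing by $C_j(0)$.

We prove the strong convergence in a half-square resting on an axis; the interior case is simpler. There $G_j=G_{0,j}+O(\lambda_j)$, with $G_{0,j}$ as in the previous proof. By Hardy's inequality, $U_j-U$ solves the Stokes system with a right-hand side which tends to zero in $H^{-1}$, and with a pressure which is bounded in $L^2$. By \eqref{tang} and \eqref{freeze}, the trace of $U_j$ on the axis is locally within $O(\lambda_j)$, in $H^{1/2}$, of a bounded set of $H^1$. So the traces converge strongly in $H^{1/2}_{\rm loc}$. Given a cut-off $\zeta$, the trace of $\zeta^2(U_j-U)$ thus has an extension $Z_j\to0$ in $H^1$. Testing with $\zeta^2(U_j-U)-Z_j$ gives $\zeta\nabla(U_j-U)\to0$ in $L^2$.
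\end{proof}

\subsection{The shape of the flow at every scale}
Let $G$ be admissible. By the Lax--Milgram theorem, \eqref{lin} has a unique symmetric solution $U[G]$ on $\R^2$ such that $U[G]-(x,-y)$ has a finite Dirichlet integral.

\begin{lem}\label{lem:shape}
Given $\epsilon_0>0$, the following holds if $\lambda$ is small enough. Let $G$ be $\lambda$-admissible and let $U=\pm U[G]$, with the appropriate sign. Then for all $t,t'\in\R$ we have $A(t)\approx N(t)>0$ and
\begin{equation}\label{shape}
A(t')\lesssim e^{3|t-t'|/2}A(t),\qquad-\frac12\leq\frac{A'(t)}{A(t)}\leq2,\qquad C(t)|A'(t)|\lesssim A(t).
\end{equation}
Moreover $U(e^t\,\cdot)/A(t)$ is within $\epsilon_0$ of an element of $\cM$, uniformly on $\{1/3\leq r\leq3\}$.
\end{lem}

\begin{proof}
Each step is a compactness argument.

\step{1}{Doubling.}
Let $M(t)=\max_sN(s)e^{-3|t-s|/2}$. The maximum exists and is positive, because $N(s)=O(1+e^s)$ and $N\not\equiv0$. We claim that $M\lesssim N$ for $\lambda$ small.

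If not, there are examples with $\lambda_j\to0$ and $N_j(t_j)/M_j(t_j)\to0$. After a dilation and a multiplication by a constant, the maximum defining $M_j(t_j)$ is attained at $s=0$, and $N_j(0)=1$. Then $N_j(t)\leq e^{3|t|/2}$ for all $t$, and $N_j(t)\leq e^{-3|t|/2}$ for $t$ between $0$ and $t_j$. By Lemmas \ref{lem:compact} and \ref{lem:liouville}, a subsequence converges to a nonzero combination of homogeneous fields with degrees in $[-1,1]$. If $t_j$ is bounded, the limit has $N(t)=0$ for some $t$. If it is unbounded, the limit has $N(t)\leq e^{-3|t|/2}$ on a half-line. Both are impossible.

\step{2}{The possible limits.}
We test \eqref{lin} with $\nabla^\perp(\zeta\Phi)$, where $\zeta=1$ on $\B_1$ and $\zeta=0$ outside $\B_2$. We have $\{U,U\}=0$, and $|G|\lesssim1+C(0)$ for $1\leq r\leq2$. This gives
\begin{equation}\label{cacc}
\int_{\B_1}|\nabla U|^2\lesssim(1+C(0))N(0)^2 .
\end{equation}
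Now take any sequence with $\lambda_j\to0$ and any $t_j$. By Step 1, a subsequence of $U_j(e^{t_j}\cdot)/N_j(t_j)$ converges to a nonzero field as in Lemma \ref{lem:liouville}, with $C=\lim C_j(t_j)$. If $C<\infty$, then \eqref{cacc} excludes the mode of degree $1-\alpha$, so the limit is a multiple of the growing mode. In all cases $(A(0),B(0))\neq(0,0)$ for the limit. Hence $|A|+|B|\approx N$ when $\lambda$ is small.

\step{3}{An invariant cone.}
We claim that $A/4<B<2A$ for all $t$. The field $U$ is smooth near the origin, where $G=0$. Step 1 gives $N(t)\gtrsim e^{3t/2}N(0)$ for $t<0$, so $\nabla U(0)\neq0$. We choose the sign so that $\Phi_{xy}(0)>0$. Then $A>0$ for very negative $t$, and $B/A\to1$ as $t\to-\infty$.

Suppose that the claim fails for a sequence $\lambda_j\to0$, and let $t_j$ be the first time at which it fails. By Step 2 we have $A_j(t_j)>0$, and the ratio $B_j/A_j$ equals $1/4$ or $2$ at $t_j$. We rescale and pass to the limit as in Step 2. By Lemma \ref{lem:liouville}(i) we must have $C=\infty$. Then \eqref{belt} and \eqref{slopes} give
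$$
\frac{C_j\,(A_jB_j'-B_jA_j')}{N_j^2}(t_j)\longrightarrow-2(a_2A_f+a_1B_f)=\frac{8}{\pi^2-4}\big(A_f^2-\pi A_fB_f+B_f^2\big).
$$
This is positive if $B_f/A_f=1/4$ and negative if $B_f/A_f=2$. In both cases the sign of $(B_j/A_j)'$ contradicts the choice of $t_j$.

\step{4}{Conclusion.}
We now know that $A\approx N$, and that every limit in Step 2 is a positive multiple of an element of $\cM$. This proves the last assertion. The first bound in \eqref{shape} is Step 1. The second holds because $A'(0)=\alpha\in[0,1]$ on $\cM$, and $A'(0)$ is continuous under uniform convergence. The third follows from \eqref{belt}.
\end{proof}

We fix $\epsilon_0$ so small that Lemmas \ref{lem:shape} and \ref{lem:family} imply
\begin{equation}\label{comparable}
|U|\approx U\cdot\nabla\sigma_0\approx\frac{r\,\Phi}{xy}\approx A(t)\qquad\mbox{for }e^t/3\leq r\leq3e^t .
\end{equation}
For the bound on $\Phi$ one integrates $U$ along circles, starting from the nearest axis.

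\subsection{The nonlinear problem}

\begin{proof}[Proof of Proposition \ref{prop:block}]
We first solve a problem in which the tension is switched off at large distances.

\step{1}{A fixed point.}
By \eqref{comparable} there is an absolute constant $K_0\geq3$ such that the stream function of any field in Lemma \ref{lem:shape} satisfies
\begin{equation}\label{harnack}
0\leq\frac{\Phi(z)}{xy}\leq K_0\frac{\Phi(z')}{x'y'}\qquad\mbox{for }z,z'\in Q,\quad\frac12\leq\frac r{r'}\leq2 .
\end{equation}
Let $\mathcal K$ be the set of the continuous odd functions which satisfy \eqref{harnack} and $\Phi(1,1)=1$. It is convex, and it is closed under locally uniform convergence. Given $R_0>1$ and $\Phi\in\mathcal K$, we let $\lambda=2c\log K_0$ and we define an odd function $G$ by
$$
G=\min\big\{\Gamma(\Phi),\ \lambda\log_+(R_0/r)\big\}\qquad\mbox{in }Q .
$$
Since $\Gamma(s)-\Gamma(s')\leq c\log_+(s/s')$, and $\Gamma=0$ on $[-1,1]$, this function is $\lambda$-admissible.

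We map $\Phi$ to the stream function of $U[G]$, divided by its value at $(1,1)$. For $c$ small this is a map of $\mathcal K$ into itself. It is continuous by the coercivity of $\fa_G$. By \eqref{shape} and \eqref{comparable}, the gradients of the functions in its image are $\lesssim r^{-1/2}+r^2$, so the image is precompact. The Schauder--Tychonoff theorem gives a fixed point.

\step{2}{The limit $R_0\to\infty$.}
The fixed points are bounded in $H^2_{\rm loc}(\R^2)$, by \eqref{shape} and \eqref{cacc}. Along a subsequence they converge to a weak solution $\Phi$ of \eqref{block}, and by Lemma \ref{lem:morrey} the velocities converge locally uniformly away from the origin. The drift $\Gamma'(\Phi)U$ is locally bounded, so $U$ is smooth. The bounds in Lemma \ref{lem:morrey} (with $A$ in place of $N$), \eqref{shape} and \eqref{comparable} pass to the limit, with $C(t)=\Gamma(\Phi(e^t,e^t))$.

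As before, $A(t)\gtrsim e^{3t/2}$ for $t<0$ implies $\Phi_{xy}(0)>0$. Thus $e^{-t}A(t)$ has a positive limit as $t\to-\infty$. For $t>0$ we have $\Phi(e^t,e^t)\approx e^tA(t)\gtrsim e^{t/2}$, so $C(t)\geq ct/4$ for large $t$. The last bound in \eqref{shape} gives $|A'|/A\leq K/(ct)$. Hence
$$
t^{-K/c}\leq A(t)\leq t^{K/c}\qquad\mbox{for large }t .
$$
Together with \eqref{comparable}, this proves \eqref{lower} and the bounds on $|U|$ and $\|\nabla U\|_{L^2(\B_r)}$. The rest of \eqref{upper} follows from \eqref{stokes} on unit discs, first with $s=2$ and then with $s=4$.

\step{3}{Proof of \eqref{hardy}.}
Near the $x$-axis we have $h/y=\int_0^1h_y(x,\tau y)\de\tau$, and similarly near the $y$-axis. So the $H^1$ norm of $h/(xy)$ on a neighbourhood of $\{1\leq r\leq2\}$ is $\lesssim\|\nabla^2h\|_{L^2(1/2<r<3)}$. On this annulus $|h/\Phi|\lesssim|h/(xy)|/A(0)$. By Lemma \ref{lem:morrey} we can apply \eqref{adams} to the measure $A(0)^{-2}|\nabla U|^2\de z$, and we get
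$$
\int_{1<r<2}\frac{h^2}{\Phi^2}|\nabla U|^2\lesssim\int_{1/2<r<3}|\nabla^2h|^2 .
$$
By scaling, the same holds on every dyadic annulus. We sum these inequalities.
\end{proof}

\section{Estimates for the induction equation}\label{Sec:ind}

\subsection{The rescaled problem}
From now on $c$ is a fixed small absolute constant, subject to one further condition in Section \ref{Sec:proof}, and $U=\nabla^\perp\Phi$ is given by Proposition \ref{prop:block}. For a large integer $n$ and a large radius $R$ we set
\begin{equation}\label{par}
L=\log R,\quad\Lambda=L^n,\quad\e=\frac1{R\Lambda^2},\quad\delta=\sqrt\e,\quad E=\frac\delta\Lambda,\quad\kappa=\frac1{R\Lambda}.
\end{equation}
Note that $E=\e R^{1/2}$ and $ER^{1/2}=\Lambda^{-2}$. We will solve
\begin{equation}\label{scaled}
\kappa(u\cdot\nabla)u+\nabla P=\Delta u+(b\cdot\nabla)b,\qquad u\cdot\nabla\psi-\e\Delta\psi=E\qquad\mbox{in }\B_R .
\end{equation}

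\emph{In the rest of the paper, $X\lesssim Y$ means that $X\leq L^kY$ for all large $R$, where the exponent $k$ is independent of $n$ and of all the other variables.} The symbol $O(\cdot)$ is used in the same sense. Only finitely many exponents $k$ will occur, and $n$ is fixed at the end, much larger than all of them. Thus a quantity which is $\lesssim\Lambda^{-1/4}$ tends to zero as $R\to\infty$.

Let $\mathcal V$ be the set of the odd functions $h\in W^{3,4}(\R^2)$, supported in $\overline{\B}_{2R}$, such that
\begin{equation}\label{setV}
\|\nabla^2h\|_{L^2}\leq\Lambda^{-1/2},\qquad\|\nabla^3h\|_{L^2}\leq\Lambda^{-1/4},\qquad\|\nabla^3h\|_{L^4}\leq R .
\end{equation}
In this section and the next we fix $h\in\mathcal V$, and we set
$$
\phi=\Phi+h,\qquad u=\nabla^\perp\phi,\qquad\cL=u\cdot\nabla-\e\Delta .
$$
By \eqref{log} we have $|\nabla h|\lesssim\Lambda^{-1/2}$ and $|\nabla^2h|\lesssim\Lambda^{-1/4}$. Since $h$ is odd, \eqref{lower} gives $|h/\Phi|\lesssim\Lambda^{-1/4}$. Outside any fixed neighbourhood of the origin it gives $|h/\Phi|\lesssim\Lambda^{-1/2}$.

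Let $m_0=\Phi_{xy}(0)$. We fix a small rectangle $\cR=[-a,a]\times[-2a,2a]$, independent of $R$ and $h$, on which
\begin{equation}\label{saddle}
|\phi|\leq1,\qquad|\nabla u|\leq2m_0,\qquad xu_1\geq\tfrac12m_0x^2,\qquad yu_2\leq-\tfrac12m_0y^2 .
\end{equation}
We then fix $r_0\leq a/8$ such that $\sigma_0\leq-2r_0$ on the horizontal sides of $\cR$, and we call $\cC=\B_{r_0}$ the \emph{core}. Let $\sigma$ be a smooth even function, with $|\sigma|\leq r$, which equals $\sigma_0$ outside $\B_{r_0/2}$. By Proposition \ref{prop:block}, in $\B_{R^2}$ we have
\begin{equation}\label{flow}
\begin{gathered}
|u|+|\nabla u|+\|\nabla u\|_{H^1}\lesssim1,\\
u\cdot\nabla\sigma\gtrsim1,\qquad|\phi|\gtrsim d,\qquad|\sigma|+|\phi|\gtrsim r\qquad\mbox{outside }\cC .
\end{gathered}
\end{equation}
In particular $|g^{(j)}(\phi)|^2\lesssim(1+d)^{-1}$ for $j=1,2,3$. So, for discs contained in $\B_{R^2}$,
\begin{equation}\label{gbound}
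\int_{\B_\rho(z)}|g^{(j)}(\phi)|^2\lesssim\rho .
\end{equation}

Choose $R_1=RL^{k_1}$ larger than $\max_{\B_{4R}}|\phi|$, and define
$$
W_0=\exp\Big(-\frac\sigma R-\sqrt{1+\phi^2/R_1^2}\Big).
$$
This weight is $\gtrsim1$ in $\B_{4R}$, and it decreases along the flow outside $\cC$. By \eqref{flow} there is $R_2=RL^{k_2}$ such that $W_0\leq e^{-L^2}$ where $\sigma\geq-7R$ and $R_2\leq r\leq2R_2$. Both radii can be chosen independently of $h$.

Let $\Omega=\B_{2R_2}$. Let $\zeta_0$ be a smooth function which equals $0$ on $(-\infty,-5]$ and $1$ on $[-4,\infty)$. We define an even function $\chi$ by
\begin{equation}\label{chi}
\cL\chi=\Xi:=\zeta_0(\sigma/R)\big(E+\e\Delta g(\phi)\big)\quad\mbox{in }\Omega,\qquad\chi=0\quad\mbox{on }\partial\Omega,
\end{equation}
and we set
$$
\psi=g(\phi)+\chi,\qquad\beta=\nabla^\perp\chi,\qquad b=\nabla^\perp\psi=g'(\phi)u+\beta,\qquad e=u\cdot\nabla\psi=u\cdot\nabla\chi .
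$$
Then $\cL\psi=E$ in $\B_{4R}$. By \eqref{flow} and \eqref{gbound},
\begin{equation}\label{source}
\|\Xi\|_{L^\infty(\Omega)}+\|\nabla\Xi\|_{L^2(\Omega)}\lesssim E .
\end{equation}

\begin{prop}\label{prop:ind}
In $\B_{4R}$ we have, for all $z$ and all $\rho>0$,
\begin{equation}\label{betabound}
|\beta|\lesssim\Lambda^{-1},\qquad\int_{\B_\rho(z)\cap\B_{4R}}|\beta|^2\lesssim\Lambda^{-2}\rho,\qquad\|\nabla\beta\|_{L^2}\lesssim R^{1/2}.
\end{equation}
Consequently, in $\B_{4R}$,
\begin{equation}\label{bbound}
|b|\lesssim1,\qquad\int_{\B_\rho(z)\cap\B_{4R}}|b|^2\lesssim\rho,\qquad\|\nabla b\|_{L^2}\lesssim R^{1/2},\qquad\|e-E\|_{L^2}\lesssim E .
\end{equation}
\end{prop}

\subsection{Two lemmas on advection and diffusion}
For a vector field $q$ we write
$$
[q]^2=\|q\|_{L^\infty}^2+\sup_{z,\ \rho\geq1}\frac1\rho\int_{\B_\rho(z)}|q|^2+\e\|\nabla q\|_{L^2}^2 .
$$

\begin{lem}\label{lem:energy}
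Let $q\in W^{2,4}$ have compact support in $\Omega$, and let $|\nabla q|$ be bounded by a fixed power of $R$. If $q\cdot\cL q\lesssim S|q|+\mathbf 1_{\cC}|q|^2$ with $S\geq0$, then
$$
[q]\lesssim(R\Lambda)^{1/2}\|S\|_{L^2}+\|q\|_{L^\infty(\cC)}+R^{-1}.
$$
\end{lem}

\begin{proof}
Let $Y=\|q\|_{L^\infty(\cC)}$ and $2\leq p\leq L$. Then
$$
\cL|q|^p+\e p|q|^{p-2}|\nabla q|^2\lesssim S|q|^{p-1}+\mathbf 1_{\cC}|q|^p .
$$
Given $z$ and $\rho\geq1/\Lambda$, we multiply by $w=2-\arctan\frac{\sigma-\sigma(z)}\rho$ and integrate. By \eqref{flow}, outside $\cC$ we have
$$
-u\cdot\nabla w-\e\Delta w\gtrsim\frac{\rho}{\rho^2+(\sigma-\sigma(z))^2},
$$
which is $\gtrsim1/\rho$ on $\B_\rho(z)$. In $\cC$ the left-hand side is $O(1/\rho)$. Therefore
\begin{equation}\label{Lp}
\e\int|q|^{p-2}|\nabla q|^2+\frac1\rho\int_{\B_\rho(z)}|q|^p\lesssim\int S|q|^{p-1}+\Big(1+\frac1\rho\Big)Y^p .
\end{equation}
Take first $p=2$ and let $J=\int S|q|+Y^2$. The choice $\rho=2R_2$ gives $\|q\|_{L^2}^2\lesssim RJ$, whence $J\lesssim R\|S\|_{L^2}^2+Y^2$. This bounds the last two terms of $[q]^2$.

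Now take $p=L$. Let $H=|q|^{p/2}$ and $J=\int S|q|^{p-1}+\Lambda Y^p$. We tile the plane with squares $\cS$ of side $1/\Lambda$ and apply Ladyzhenskaya's inequality on each of them. By \eqref{Lp},
$$
\int H^4\lesssim\sup_{\cS}\int_{\cS}H^2\ \Big(\int|\nabla H|^2+\Lambda^2\int H^2\Big)\lesssim\frac J\Lambda\Big(\frac J\e+\Lambda^2RJ\Big)=2R\Lambda J^2 .
$$
The $p$-th root of any fixed power of $R$ is a constant. So H\"older's inequality gives
$$
\|q\|_{L^{2p}}^p\lesssim(R\Lambda)^{1/2}\big(\|S\|_{L^2}\|q\|_{L^{2p}}^{p-1}+\Lambda Y^p\big),
$$
and hence $\|q\|_{L^{2p}}\lesssim(R\Lambda)^{1/2}\|S\|_{L^2}+Y$. Finally, $|q|\geq\|q\|_{L^\infty}-R^{-1}$ on a disc whose radius is a fixed power of $1/R$. Thus $\|q\|_{L^\infty}\lesssim\|q\|_{L^{2p}}+R^{-1}$.
\end{proof}

\begin{lem}\label{lem:grad}
For every fixed $s\leq a/2$,
$$
\delta\|\nabla w\|_{L^\infty(\B_s)}\lesssim\|w\|_{L^\infty(\B_{2s})}+\|\cL w\|_{L^\infty(\B_{2s})}.
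$$
\end{lem}

\begin{proof}
Let $X(t)$ be a trajectory of $u$ with $X(0)\in\B_s$. By \eqref{saddle} it stays in $\B_{3s/2}$ for $-t_0\leq t\leq0$, with $t_0>0$ fixed. For $|\xi|\leq1$, the function $\tilde w(t,\xi)=w(X(t)+\delta\xi)$ solves
$$
\partial_t\tilde w+\frac{u(X+\delta\xi)-u(X)}\delta\cdot\nabla_\xi\tilde w-\Delta_\xi\tilde w=(\cL w)(X+\delta\xi).
$$
The drift is bounded by $2m_0$. The claim is the interior gradient estimate for the heat equation with bounded drift and bounded source \cite{Li}.
\end{proof}

\subsection{Bounds for the reconnecting field}

\begin{proof}[Proof of Proposition \ref{prop:ind}]
We follow the field upstream of the core, then through the core, and then downstream.

\step{1}{A differential inequality.}
Testing \eqref{chi} with $\chi$ and using elliptic regularity, we see that $\|\chi\|_{W^{3,4}(\Omega)}\leq R^k$ for some fixed $k$. In the region $\{\sigma<-5R\}$ we have $\cL\chi=0$ and $\cL\exp(\sigma)\geq0$. The maximum principle gives $|\chi|\leq KR^k\exp(\sigma+5R)$ there. By interpolation, $\beta$ and $\nabla\beta$ are $O(R^{-10})$ where $\sigma\leq-6R$.

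Let $W=\zeta_1(\sigma/R)\,\zeta_2(r/R_2)\,W_0$. Here $\zeta_1$ increases from $0$ to $1$ on $[-7,-6]$, and $\zeta_2$ decreases from $1$ to $0$ on $[1,3/2]$. Let $\zeta_3\geq0$ be smooth, supported in $\cC$ and positive at the origin. We set
$$
q=\omega\beta,\qquad\omega=W\,(|u|^2+\zeta_3)^{-1/2}.
$$
Then $\omega\lesssim1$, and $\omega\gtrsim1$ in $\B_{4R}$. Since $\cL\beta=(\beta\cdot\nabla)u+\nabla^\perp\Xi$, we have
$$
\cL q=(q\cdot\nabla)u+(u\cdot\nabla\omega)\beta+\omega\nabla^\perp\Xi-\e(\Delta\omega)\beta-2\e(\nabla\omega\cdot\nabla)\beta .
$$
The terms in which a derivative falls on $\zeta_1$ or $\zeta_2$ are $O(R^{-10})$. Outside $\cC$ we have $u\cdot\nabla W_0\leq0$. Up to those terms, and with $\tau=u/|u|$, the first two summands therefore contribute to $q\cdot\cL q$ at most
$$
q\cdot(q\cdot\nabla)u-|q|^2\,\tau\cdot(\tau\cdot\nabla)u\leq K|\nabla u|\,|q|\,|q\cdot\tau^\perp| .
$$
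The stretching of the component parallel to $u$ has cancelled. The other component is controlled by Ohm's law, because $\beta\cdot u^\perp=e=\Xi+\e\Delta\chi$. We conclude that $q\cdot\cL q\lesssim S|q|+\mathbf 1_{\cC}|q|^2$ in $\Omega$, with
$$
S=|\nabla u||\Xi|+|\nabla\Xi|+\e|\nabla q|+\e(1+|\nabla^2u|)|q|+R^{-10}.
$$
By \eqref{flow} and \eqref{source} we have $\|S\|_{L^2(\Omega)}\lesssim E+\delta[q]$, that is
\begin{equation}\label{Sbound}
(R\Lambda)^{1/2}\|S\|_{L^2(\Omega)}\lesssim\Lambda^{-3/2}+\Lambda^{-1/2}[q].
\end{equation}

\step{2}{Upstream of the core.}
Let $\zeta$ decrease from $1$ to $0$ on $[-2r_0,-r_0]$. The function $\zeta(\sigma)$ is nonincreasing along the flow and vanishes in $\cC$. So Lemma \ref{lem:energy} applies to $\zeta(\sigma)q$, with the same $S$ and with no contribution from the core. Let $Z$ be the maximum of $|\beta|$ on the horizontal sides of $\cR$. We obtain
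\begin{equation}\label{Zbound}
Z\lesssim\Lambda^{-3/2}+\Lambda^{-1/2}[q].
\end{equation}

\step{3}{Through the core.}
By \eqref{saddle}, $|\partial_x\phi|\geq m_0a$ on the horizontal sides of $\cR$. Since $\chi$ is even, on both sides $\chi=\Psi(\phi)$ for one even function $\Psi$ on $\R$, with $|\Psi'|\lesssim Z$. Let $\Psi_\delta$ be a mollification of $\Psi$ at the scale $\delta$, and let $w=\chi-\Psi_\delta(\phi)$. In $\cR$ we have $\Xi=E$, and hence
$$
|\cL w|=|E+\e\Delta\Psi_\delta(\phi)|\lesssim E+\delta Z .
$$
On the horizontal sides $|w|\lesssim\delta Z$. On the vertical sides $|w|$ is bounded by a fixed power of $R$.

We use two barriers. With $\e'=8\e/m_0$, let
$$
w_1=1+\log\frac{4a^2+\e'}{y^2+\e'},\qquad w_2=\exp\frac{x^2-a^2}\delta .
$$
Then $1\leq w_1\lesssim1$. Writing $\xi=y^2/\e'$ and using \eqref{saddle}, we find
$$
\cL w_1\geq m_0\frac{4\xi^2+3\xi+1}{4(1+\xi)^2}\geq\frac{m_0}4,\qquad
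\cL w_2\geq\Big(\big(\tfrac{m_0}\delta-4\big)x^2-2\delta\Big)w_2\geq-\exp\Big(-\frac{a^2}{2\delta}\Big).
$$
By the maximum principle, $|w|\leq L^k(E+\delta Z)w_1+R^kw_2$ in $\cR$, for some fixed $k$. Thus $|w|\lesssim E+\delta Z$ in $\B_{a/2}$, and Lemma \ref{lem:grad} gives
\begin{equation}\label{corebound}
\|q\|_{L^\infty(\cC)}\lesssim E/\delta+Z=\Lambda^{-1}+Z .
\end{equation}

\step{4}{Conclusion.}
We apply Lemma \ref{lem:energy} to $q$. By \eqref{Sbound}, \eqref{Zbound} and \eqref{corebound},
$$
[q]\lesssim\Lambda^{-1}+\Lambda^{-1/2}[q].
$$
The last term is absorbed, and we get \eqref{betabound} because $(\delta\Lambda)^{-1}=R^{1/2}$. The bounds \eqref{bbound} follow from \eqref{gbound} and from the identity $e-E=\e\Delta\psi$.
\end{proof}

\section{Estimates for the Lorentz force}\label{Sec:force}

We now show that the Lorentz force of $b$ is close to that of the strands alone. The space $H^{-1}(\B_{3R})$ carries the norm dual to $\|\nabla V\|_{L^2}$.

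\begin{prop}\label{prop:force}
The field $F=(b\cdot\nabla)b-\Gamma'(\phi)(u\cdot\nabla)u$ satisfies
$$
\|F\|_{L^2(\B_{3R})}+\|F\|_{H^{-1}(\B_{3R})}\lesssim\Lambda^{-1},\qquad\|F\|_{L^4(\B_{3R})}\lesssim R^{1/2}.
$$
\end{prop}

\begin{proof}
We write $g'$ and $g''$ for $g'(\phi)$ and $g''(\phi)$.

\step{1}{Derivatives along the flow.}
For a compactly supported field $w$, expanding the square of $\cL w$ and integrating by parts gives
\begin{equation}\label{maxreg}
\|(u\cdot\nabla)w\|_{L^2}^2+\e^2\|\nabla^2w\|_{L^2}^2\leq\|\cL w\|_{L^2}^2+2\e\|\nabla u\|_{L^\infty}\|\nabla w\|_{L^2}^2 .
\end{equation}
Take $w=\zeta\beta$, where $\zeta$ is a cut-off between $\B_{3R}$ and $\B_{4R}$. By \eqref{flow}, \eqref{source} and \eqref{betabound}, the right-hand side is $\lesssim\Lambda^{-2}$. Using also the inequality $\|\nabla w\|_{L^4}^2\lesssim\|w\|_{L^\infty}\|\nabla^2w\|_{L^2}$, we obtain
\begin{equation}\label{along}
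\|(u\cdot\nabla)\beta\|_{L^2(\B_{3R})}\lesssim\Lambda^{-1},\qquad\|\nabla\beta\|_{L^4(\B_{3R})}\lesssim R^{1/2}.
\end{equation}

\step{2}{The bounds in $L^2$ and $L^4$.}
Since $\beta\cdot\nabla\phi=-e$,
$$
F=g'(u\cdot\nabla)\beta+g'(\beta\cdot\nabla)u-g''e\,u+(\beta\cdot\nabla)\beta .
$$
Thus $|F|\lesssim|\beta|+|\nabla\beta|$, which gives the $L^4$ bound. The first two terms are $O(\Lambda^{-1})$ in $L^2$. The third is $O(ER^{1/2})=O(\Lambda^{-2})$, by \eqref{gbound} and \eqref{bbound}. For the last one we decompose $\beta$ along $u$ and $u^\perp$, and get
\begin{equation}\label{split}
|u|\,|(\beta\cdot\nabla)\beta|\leq|\beta|\,|(u\cdot\nabla)\beta|+|e|\,|\nabla\beta|,\qquad|e|\lesssim E+\e|\nabla\beta| .
\end{equation}
Outside $\cC$ we have $|u|\gtrsim1$. There the $L^2$ norm of $(\beta\cdot\nabla)\beta$ is $\lesssim\Lambda^{-2}+ER^{1/2}+\e R=3\Lambda^{-2}$.

In $\cR$ we have $|\cL\beta|\lesssim\Lambda^{-1}$. Lemma \ref{lem:grad} then gives $|\nabla\beta|\lesssim(\delta\Lambda)^{-1}$ in $\B_{a/2}$, and hence $|e||\nabla\beta|\lesssim\Lambda^{-2}$. For $\delta\leq\rho\leq r_0$, we apply \eqref{maxreg} to $\beta$ multiplied by a cut-off between $\B_\rho$ and $\B_{2\rho}$. Since $|u|\lesssim r$, we find $\|(u\cdot\nabla)\beta\|_{L^2(\B_\rho)}\lesssim\rho/\Lambda$. By \eqref{split} and $|u|\gtrsim r$, the $L^2$ norm of $(\beta\cdot\nabla)\beta$ is $\lesssim\Lambda^{-2}$ on each of the at most $L$ dyadic annuli between $\B_\delta$ and $\cC$. On $\B_\delta$ the same bound follows from the pointwise bounds on $\beta$ and $\nabla\beta$.

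\step{3}{The bound in $H^{-1}$.}
We have $F=\dive\Sigma$, where $\Sigma=b\otimes b-(g')^2u\otimes u$, and $|\Sigma|\lesssim\Lambda^{-1}$. Let $\zeta$ be a cut-off which vanishes in $\cC$ and outside $\B_{4R}$, equals $1$ on $\B_{3R}\setminus\B_{2r_0}$, and satisfies $|\nabla\zeta|\lesssim1/r$. Since $(1-\zeta)\Sigma$ is $O(\Lambda^{-1})$ in $L^2(\B_{3R})$, we only have to consider $\zeta\Sigma$.

In $\B_{4R}\setminus\cC$ we write
$$
b=Mu+e\,\mathbf n,\qquad M=g'+\frac{\beta\cdot u}{|u|^2},\qquad\mathbf n=\frac{u^\perp}{|u|^2}.
$$
There $|M|\lesssim1$ and $\|M\|_{H^1}\lesssim R^{1/2}$. Then
$$
\zeta\Sigma=J\otimes u+O(|e||b|),\qquad J:=\zeta\big(M^2-(g')^2\big)u,
$$
and $\|eb\|_{L^2}\lesssim ER^{1/2}=\Lambda^{-2}$ by \eqref{bbound}. It remains to prove that
\begin{equation}\label{goal}
\Big|\int(J\cdot\nabla)V\cdot u\Big|\lesssim\Lambda^{-1}\|\nabla V\|_{L^2},\qquad V\in H^1_0(\B_{3R}).
\end{equation}

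The field $J$ is not small in $L^2$, but it is almost divergence-free. Indeed $u\cdot\nabla g'=0$, and $\dive b=0$ gives $u\cdot\nabla M=-\dive(e\mathbf n)$. Hence $\dive J=D_1+\dive D_2$, with
\begin{align*}
D_1&=\big(M^2-(g')^2\big)u\cdot\nabla\zeta-2\zeta EM\dive\mathbf n+2(e-E)\,\mathbf n\cdot\nabla(\zeta M),\\
D_2&=-2\zeta M(e-E)\,\mathbf n .
\end{align*}
By \eqref{gbound} and \eqref{betabound}, the function $|M^2-(g')^2|$ is $\lesssim\Lambda^{-1}$, and its integral over any disc of radius $\rho$ is $\lesssim\rho/\Lambda$. Using also \eqref{bbound} and $\|\nabla u\|_{L^2}\lesssim1$, we obtain
$$
\|D_1\|_{L^1}+\|D_2\|_{L^2}\lesssim\Lambda^{-1},\qquad\|D_1\|_{L^2}\lesssim R .
$$
Let $J=\nabla^\perp H+\nabla p$ be the Helmholtz decomposition in $\R^2$. By \eqref{log}, $\|\nabla p\|_{L^2(\B_{3R})}\lesssim\Lambda^{-1}$. Summing over dyadic annuli, we get $|H|\lesssim|z|^{-1}*|J|\lesssim\Lambda^{-1}$. Finally,
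$$
\int(J\cdot\nabla)V\cdot u=\int(\nabla p\cdot\nabla)V\cdot u+\int H\,\{u,V\},
$$
and \eqref{goal} follows from \eqref{flow}.
\end{proof}

\section{Fast magnetic reconnection}\label{Sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We solve \eqref{scaled} by a fixed point argument in $\mathcal V$, and then we rescale.

\step{1}{Definition of the map.}
Given $h\in\mathcal V$, let $u,b,F$ be as above. Let $v=\nabla^\perp\bar h$, with $\bar h\in H^2_0(\B_{3R})$, be the unique solution of
\begin{equation}\label{veq}
\fa_{\Gamma(\phi)}(v,V)=-\int\big(\Gamma(\phi)-\Gamma(\Phi)\big)\{U,V\}+\int\big(F-\kappa(u\cdot\nabla)u\big)\cdot V
\end{equation}
for all divergence-free $V\in H^1_0(\B_{3R})$. By uniqueness $\bar h$ is odd. We set $\mathcal Th=\zeta(r/R)\bar h$, where $\zeta$ is a fixed cut-off which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

By \eqref{block}, equation \eqref{veq} says that
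$$
-\Delta(U+v)+\nabla P=\Gamma'(\phi)(u\cdot\nabla)(U+v)+F-\kappa(u\cdot\nabla)u .
$$
If $\mathcal Th=h$, then $U+v=u$ in $\B_R$. So $(u,b)$ solves \eqref{scaled}, and it is smooth in $\B_R$ by elliptic regularity.

\step{2}{The set $\mathcal V$ is invariant.}
Since $|h/\Phi|\leq1/2$, we have $|\Gamma(\phi)-\Gamma(\Phi)|\leq2c|h/\Phi|$. Also $\kappa\|u\otimes u\|_{L^2(\B_{3R})}\lesssim\kappa R=\Lambda^{-1}$. We take $V=v$ in \eqref{veq}, and we use \eqref{hardy} and Proposition \ref{prop:force}. This gives
$$
\|\nabla^2\mathcal Th\|_{L^2}+\|\nabla v\|_{L^2}\leq Kc\|\nabla^2h\|_{L^2}+L^k\Lambda^{-1}.
$$
Here $K$ does not depend on $c$. Our last condition on $c$ is $Kc\leq1/2$. Then the right-hand side is at most $\Lambda^{-1/2}$.

Next, $v$ solves the Stokes system with right-hand side
$$
\Gamma'(\phi)(u\cdot\nabla)v+\big((\Gamma'(\phi)u-\Gamma'(\Phi)U)\cdot\nabla\big)U+F-\kappa(u\cdot\nabla)u .
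$$
The field $\Gamma'(\phi)u-\Gamma'(\Phi)U$ vanishes in $\cR$. Elsewhere it is $\lesssim|h/\Phi|+|\nabla h|\lesssim\Lambda^{-1/2}$. So the right-hand side is $O(\Lambda^{-1/2})$ in $L^2(\B_{3R})$. Summing \eqref{stokes} over unit discs, we get $\|\nabla v\|_{H^1(\B_{5R/2})}\lesssim\Lambda^{-1/2}$. Then the right-hand side is $O(R^{1/2})$ in $L^4(\B_{5R/2})$, and we apply \eqref{stokes} again. Altogether
$$
\|\nabla^3\mathcal Th\|_{L^2}\lesssim\Lambda^{-1/2},\qquad\|\nabla^3\mathcal Th\|_{L^4}\lesssim R^{1/2}.
$$
So $\mathcal Th$ satisfies \eqref{setV}, provided that $n$, and then $R$, are large.

\step{3}{The fixed point.}
The set $\mathcal V$ is convex, and it is compact in $C^2$. Suppose that $h_j\to h$ in $C^2$. The corresponding $\chi_j$ are bounded in $W^{3,4}(\Omega)$, and by uniqueness in \eqref{chi} they converge to $\chi$ in $C^2$. Then $F_j\to F$ uniformly and $v_j\to v$ in $H^1$. By compactness, $\mathcal Th_j\to\mathcal Th$ in $C^2$. Schauder's theorem gives a fixed point.

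\step{4}{Rescaling.}
Let $(u,b)$ be the solution of \eqref{scaled} just found. In the unit disc we set
\begin{equation}\label{rescale}
u^*(z)=\frac\nu\Lambda\,u(Rz),\qquad b^*(z)=\nu\Big(\frac R\Lambda\Big)^{1/2}b(Rz).
\end{equation}
By \eqref{par}, this is a steady solution of \eqref{eq:mhd} with viscosity $\nu$. Its resistivity and its electric field are
$$
\eta=\frac{\nu}{R^2\Lambda^3},\qquad E^*=\frac{\nu^2}{\Lambda^{7/2}} .
$$
Every sufficiently large value of $\nu/\eta$ is attained for some large $R$, and $L\leq\ell$. This gives \eqref{rate}. Both fields vanish at the origin by symmetry. Finally, \eqref{flow} and \eqref{bbound} give
$$
\|u^*\|_{L^\infty}\lesssim\frac\nu\Lambda,\qquad\|b^*\|_{L^2}^2\lesssim\frac{\nu^2}\Lambda,\qquad\nu\|\nabla u^*\|_{L^2}^2+\eta\|\nabla b^*\|_{L^2}^2\lesssim\frac{\nu^3}{\Lambda^2},
$$
and \eqref{bounds} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
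We work with the solution $(u,b)$ in $\B_R$.

\step{1}{A stream tube.}
Let $s_0=R\Lambda^{-5}$. For $s_0\leq s\leq2s_0$, let
$$
\mathcal D_s=\{z\in\overline Q\cap\overline\B_R:\ \phi\leq s\},\qquad\gamma_s=\{z\in\mathcal D_s:\ \phi=s\}.
$$
By \eqref{flow}, $d\lesssim s_0$ in $\mathcal D_s$ and $d\gtrsim s_0$ on $\gamma_s$. So $\sigma=\pm r$ at the points of $\mathcal D_s$ with $r\geq R/100$. Since $u\cdot\nabla\sigma\neq0$, the function $\phi$ is strictly monotone on the two arcs of $\partial\B_R\cap\overline Q$ on which $\sigma=\pm R$. Along the flow on $\gamma_s$ we have $1\lesssim\dot\sigma\lesssim1$. It follows that $\gamma_s$ is a single trajectory, running from $\sigma=-R$ to $\sigma=R$. The boundary of $\mathcal D_s$ consists of $\gamma_s$, two segments of the axes and two short arcs.

Every $z\in\mathcal D_s$ is at distance $\lesssim s_0$ from a point $z'\in\gamma_s$. By \eqref{bbound} and Morrey's lemma \cite{Gi}, the $C^{1/2}$ seminorm of $\psi$ is $\lesssim1$. Hence
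\begin{equation}\label{across}
|\sigma(z)-\sigma(z')|\leq R/100,\qquad|\psi(z)-\psi(z')|\lesssim s_0^{1/2}=ER\,\Lambda^{-1/2}.
\end{equation}

\step{2}{A streamline along which the flux is frozen.}
We parametrize $\gamma_s$ by the time $t$ of the flow. The area element is $\mathrm ds\,\mathrm dt$, and $\mathcal D_{2s_0}$ has area $\lesssim Rs_0$. By the last bound in \eqref{bbound}, we can choose $s$ so that
$$
\int_{\gamma_s}|e-E|\de t\lesssim E\,(R/s_0)^{1/2}\leq ER/\Lambda .
$$
Since $\frac{\mathrm d}{\mathrm dt}\psi(\gamma_s(t))=e$, this has two consequences.
\begin{enumerate}[(a)]
\item On any part of $\gamma_s$ along which $\sigma$ increases by at least $R/10$, the function $\psi$ increases by an amount $\gtrsim ER$.
\item The values taken by $\psi$ at the points of $\gamma_s$ where $e\leq0$ form a set of measure $\lesssim ER/\Lambda$. Any other value is taken at most once on $\gamma_s$, and transversally.
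\end{enumerate}

\step{3}{The exchange.}
By (a), (b) and Sard's theorem, there is a point $z_-\in\gamma_s$ with $-R/2\leq\sigma(z_-)\leq-R/4$ and with the following property. The number $\psi_-=\psi(z_-)$ is a regular value of $\psi$ in $\B_R$, and it is taken on $\gamma_s$ only at $z_-$, transversally. By (a) and \eqref{across}, we have $\psi>\psi_-$ on the $x$-axis in $\B_R$, and $\psi\neq\psi_-$ on the two short arcs.

The magnetic line through $z_-$ is a component of the regular level set $\{\psi=\psi_-\}$. So it does not meet the $x$-axis. It crosses into the compact set $\mathcal D_s$ at $z_-$, and it must leave this set again. The only possible exit is through the $y$-axis. Since $\psi$ is even, the line contains the mirror image of $z_-$ in the $y$-axis.

In the same way we find $z_+\in\gamma_s$, with $R/4\leq\sigma(z_+)\leq R/2$, whose magnetic line does not meet the $y$-axis and contains the mirror image of $z_+$ in the $x$-axis.

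The flow takes $z_-$ to $z_+$ in a time $\lesssim R$. On the way, $r\leq R/2$ and $d\gtrsim R\Lambda^{-5}$. After the rescaling \eqref{rescale}, the time is $\lesssim\Lambda/\nu$ and the distance from the axes is $\gtrsim\Lambda^{-5}$. This proves the theorem.
\end{proof}

\begin{rem}
Logarithms are lost both in the estimates and in the construction itself. The speed of the building block varies by a power of $\log R$ between the core and the boundary, and the strands have to be somewhat thicker than $\eta^{1/2}$ in order to survive the resistivity. We do not know whether \eqref{bounds} is compatible with a rate $E$ which is independent of $\eta$.
\end{rem}

\end{document}
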